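\documentclass[a4paper]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\usepackage{mathpazo}
\usepackage{microtype}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\Sph}{\mathrm{Sph}}
\newcommand{\CP}{\mathbb{CP}^1}
\newcommand{\cS}{\mathsf{S}}
\newcommand{\cG}{\mathsf{G}}
\newcommand{\LL}{\mathcal{L}}

\begin{document}

{\large \bfseries The topological recursion for moduli spaces of spherical surfaces}

\bigskip

A branched cover of the round sphere is a surface of curvature one with cone points and trivial holonomy. Hurwitz numbers count such surfaces, and both single and double Hurwitz numbers are now known to obey the topological recursion. If the holonomy is allowed to range over all representations in $\mathrm{SO}(3)$, then the natural count is the symplectic volume of the moduli space of spherical surfaces with given cone angles. This is also the counterpart in positive curvature of the Weil--Petersson volume computed by Mirzakhani.

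\medskip

We prove that these volumes are finite and determine them in every genus, with no bound on the cone angles. Their signed Laplace transforms are produced by the topological recursion on the spectral curve $x=\cosh\sqrt{z}$, $y=z$. Along the way, we obtain an ELSV formula and a polynomial structure whose leading term is the product of the volumes of Witten and Kontsevich. The proof averages the Gromov--Witten classes of flat $\CP$-bundles over their holonomy.

\bigskip
\hrule

\tableofcontents
\setlength{\parskip}{4pt}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

\subsection{Hurwitz numbers and spherical surfaces}

The ELSV formula expresses single Hurwitz numbers as integrals over $\Mbar_{g,n}$~\cite{elsv}. Do and Karev conjectured that double Hurwitz numbers obey the topological recursion, reduced this to a polynomial structure, and proposed it as a route to a similar formula~\cite{do-kar}. Their conjecture has since been proved~\cite{bdklm} and extended to hypergeometric tau-functions~\cite{bdks}. We establish the same three properties (recursion, polynomiality and an ELSV formula) for the problem in which the map to the sphere is multivalued.

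A \emph{spherical surface} of type $(g,n)$ is a closed oriented genus $g$ surface with a metric of curvature one and $n$ labelled cone points, of angles $2\pi\theta_1,\ldots,2\pi\theta_n$. It is described by a developing map to $\CP$ with holonomy in $\mathrm{SO}(3)$. Let $\Sph_{g,n}(\theta)$ be the moduli space of such surfaces. There is no uniformisation theorem here. A conformal class may contain no such metric or many~\cite{che-lin}, and the moduli space can have arbitrarily many components~\cite{mon-pan}. It has been described for $(g,n)=(0,3)$ by Eremenko~\cite{ere} and for $(1,1)$ by Eremenko, Mondello and Panov~\cite{emp}.

Throughout, $n\geq1$, $2g-2+n>0$ and $N=3g-3+n$. Call $\theta\in\mathbb{R}^n$ \emph{generic} if none of the numbers $2\theta_i$ and $\pm\theta_1\pm\cdots\pm\theta_n$ is an integer. For such $\theta$, let $X(\theta)$ be the space of conjugacy classes of representations of the punctured surface group in $\mathrm{SO}(3)$ that send the $i$th peripheral loop to a rotation by $2\pi\theta_i$. It is a compact symplectic orbifold of dimension $2N$. A pants decomposition gives action-angle coordinates almost everywhere: the rotation angles $2\pi\beta_e$ of its curves, with $0<\beta_e<\frac12$, and the twist angles $2\pi\tau_e$, with $\tau_e\in\mathbb{R}/\mathbb{Z}$~\cite{gol,jef-wei}. We normalise the Liouville measure, which is invariant under the mapping class group, by
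\[
\dd\nu=\prod_e\dd\beta_e\,\dd\tau_e .
\]
By a theorem of Luo, the holonomy gives local coordinates on $\Sph_{g,n}(\theta)$~\cite{luo}.

\begin{definition}
For generic $\theta\in\mathbb{R}_{>0}^n$, the \emph{spherical volume} $V_{g,n}(\theta)$ is the volume of the orbifold $\Sph_{g,n}(\theta)$ with respect to the pullback of $\nu$.
\end{definition}

\begin{remark}
Some comments on the definition are in order.
\begin{itemize}
\item For $\rho\in X(\theta)$, count the developing maps with holonomy $\rho$ whose source lies in a fundamental domain for the mapping class group, weighted by automorphisms. The integral of this count is $V_{g,n}(\theta)$, which is thus a non-abelian Hurwitz number.
\item Up to powers of $2\pi$, the measure is the spherical version of the Fenchel--Nielsen expression for the Weil--Petersson measure.
\item The moduli space is usually not compact, so finiteness requires proof.
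\end{itemize}
\end{remark}

\subsection{The main theorem}

Write $\varepsilon(\theta)=\prod_i\operatorname{sgn}(\sin\pi\theta_i)$.

\begin{theorem}\label{thm:main}
The spherical volumes are finite. The correlation differentials of the spectral curve
\begin{equation}\label{eq:curve}
x(z)=\cosh\sqrt z\qquad\text{and}\qquad y(z)=z
\end{equation}
satisfy, for $2g-2+n>0$ and $\operatorname{Re}\sqrt{z_i}>0$,
\[
\omega_{g,n}=(-1)^{N}\,\dd_1\cdots\dd_n\int_{\mathbb{R}_{>0}^n}\varepsilon(\theta)\,V_{g,n}(\theta)\prod_{i=1}^ne^{-\theta_i\sqrt{z_i}}\,\dd\theta_i .
\]
\end{theorem}

We recall the recursion of Chekhov, Eynard and Orantin~\cite{eyn-ora} in this setting. The function $x$ is entire, and $\dd x$ has simple zeroes at $a_j=-\pi^2j^2$ for $j\geq1$. Let $\iota_j$ be the local involution at $a_j$ that preserves $x$. Put $\omega_{0,2}=\dd z_1\,\dd z_2/(z_1-z_2)^2$ and
\begin{multline*}
\omega_{g,n}(z_1,\ldots,z_n)=\sum_j\operatorname*{Res}_{z=a_j}\frac{\dd z_1}{(z_1-z)\,(y(z)-y(\iota_jz))\,\dd x(z)}\\
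\times\Big[\omega_{g-1,n+1}(z,\iota_jz,z_2,\ldots,z_n)+\sum\omega_{g_1,|I|+1}(z,z_I)\,\omega_{g_2,|I'|+1}(\iota_jz,z_{I'})\Big].
\end{multline*}
The inner sum runs over $g_1+g_2=g$ and $I\sqcup I'=\{2,\ldots,n\}$, omitting terms of type $(0,1)$. Since there are infinitely many branch points, we run the recursion with $j\leq J$ and let $J\to\infty$. The existence of the limit is part of the theorem.

Appendix~\ref{sec:data} lists the volumes for $N\leq1$ and checks them against the Gauss--Bonnet theorem.

\subsection{Ramifications and applications}

We deduce Theorem~\ref{thm:main} from an ELSV formula, stated as Theorem~\ref{thm:elsv}. That formula also gives the following polynomial structure. Here $W^+(\theta)$ is Witten's volume of a moduli space of flat connections, recalled in equation~\eqref{eq:witten}.

\begin{corollary}\label{cor:poly}
On almost every coset of $(2\mathbb{Z})^n$, the volume $V_{g,n}(\theta)$ agrees for all positive $\theta$ with a single polynomial in $\theta_1^2,\ldots,\theta_n^2$ of degree at most $N$. Its part of degree $N$ is
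\[
2^g\,W^+(\theta)\int_{\Mbar_{g,n}}\exp\Big(\frac14\sum_{i=1}^n\theta_i^2\psi_i\Big).
\]
\end{corollary}

Mirzakhani computed the volumes of moduli spaces of hyperbolic surfaces~\cite{mir}, and Eynard and Orantin identified her recursion with the topological recursion~\cite{eyn-ora-wp}. Her polynomials extend to small cone angles~\cite{twz,do-nor}. Volumes for flat cone surfaces were computed by McMullen~\cite{mcm} and Sauvaget~\cite{sau}. Theorem~\ref{thm:main} treats the remaining geometry, for which we know of no earlier formula in general genus. Our formulas are asserted for almost all angles. In particular, we make no claim about integer angles, where classical Hurwitz spaces occur.

The proof borrows several ideas. Averaging over an invariant transverse measure goes back to Ruelle and Sullivan~\cite{rue-sul}, our degenerations are of Gieseker type~\cite{gie}, and Lemma~\ref{lem:tail} is an instance of Seidel's representation~\cite{sei}. The argument for Theorem~\ref{thm:elsv} adapts Teleman's use of Harer stability~\cite{tel}. The resulting graph sum resembles a large $r$ limit of the shifted $r$-spin class of Pandharipande, Pixton and Zvonkine~\cite{ppz2}, and a spectral curve similar to~\eqref{eq:curve} occurs for the complex Liouville string~\cite{cemr}. We do not use either resemblance.

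The paper is organised as follows.
\begin{itemize}
\item In Section~\ref{sec:average}, we construct classes $\cS_{g,n}(\theta)$ on $\Mbar_{g,n}$ whose integrals are the spherical volumes.
\item In Section~\ref{sec:structure}, we determine how these classes behave under shifts of the angles, on the boundary, and on the locus of smooth curves.
\item In Section~\ref{sec:proof}, we show that these properties force an ELSV formula, and deduce the topological recursion.
\end{itemize}

\section{Averaging over the holonomy}\label{sec:average}

Cohomology has real coefficients, so an orbifold has the same cohomology as its coarse space. The word \emph{definable} refers to the o-minimal structure $\mathbb{R}_{\mathrm{an},\exp}$. We use the standard triangulation, quotient and uniform finiteness theorems for such structures~\cite{vdd,vdd-mil}.

\subsection{Flat bundles and their degenerations}

Let $(C;x_1,\ldots,x_n)$ be a point of Teichm\"uller space and let $\rho\in X(\theta)$. These give a flat $\CP$-bundle on the punctured curve. Near $x_i$, take a local coordinate $z$ and a flat stereographic coordinate $w$ on the fibres, such that the fixed points of the local holonomy are $w=0,\infty$ and
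\[
p=w\,z^{-\theta_i}
\]
is single-valued. Using $p$ as a fibre coordinate at $z=0$ extends the bundle to a $\CP$-bundle $P_\theta\to C$ with a logarithmic connection. Replacing $\theta_i$ by $-\theta_i$ leaves $P_\theta$ unchanged. Replacing it by $\theta_i+1$ or $\theta_i-1$ performs the elementary modification at the point $p=0$ or $p=\infty$ over $x_i$, respectively.

The \emph{degree} of a section $s$ is $\deg s^*T$, where $T$ is the vertical tangent bundle. Its parity depends only on $\rho$ and $\theta$. Let $X^+(\theta)$ be the locus where this is the parity of $n$, and let $X^-(\theta)$ be the complement. With $\sigma_j=(-1)^{j-1}$, Witten's formula~\cite{wit,jef-wei} gives their volumes as
\begin{equation}\label{eq:witten}
W^+(\theta)=\frac{2\,\varepsilon(\theta)}{4^g}\sum_{j\geq1}\sigma_j^{\,n}\Big(\frac2{\pi j}\Big)^{2g-2+n}\prod_{i=1}^n\sin\pi j\theta_i ,
\end{equation}
and the same expression with $\sigma_j^{\,n+1}$ for $W^-(\theta)$. To confirm the normalisation, note that for $(g,n)=(0,3)$ and $\theta\in(0,1)^3$, the series is the indicator function for the existence of a spherical triangle with angles $\pi\theta_i$. The general case follows by integrating over the $\beta_e$, since parities add under gluing.

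Next, we let the curve degenerate. In a plumbing chart of $\Mbar_{g,n}$, it consists of pieces joined by necks $xy=t$. Suppose that the holonomy around a neck has angle $2\pi\beta$ with $0<\beta<\frac12$. On the two sides, we have fibre coordinates $p=wx^{-\beta}$ and $p'=w'y^{\beta}$ as above. The flat coordinates are glued by $w'=e^{2\pi\ii\tau}w$, so
\[
p'=mp,\qquad\text{where }m=e^{2\pi\ii\tau}t^\beta .
\]
Write $t=u^2m$, so that $u$ and $m$ both tend to zero with $t$. Introduce coordinates $\xi,\eta$ on the neck and $p''$ on the fibres by
\begin{equation}\label{eq:neck}
x\,\xi^{-1}=u,\qquad\xi\eta=m,\qquad y\,\eta^{-1}=u,\qquad p''=\xi p=p'/\eta .
\end{equation}
These equations define a family of nodal curves with $\CP$-bundles for all small $u$ and $m$. At $u=m=0$, the node of the stable curve is replaced by a chain of two rational curves, each carrying the Hirzebruch surface $\mathbb{F}_1$. The section of degree $-1$ is $p''=\infty$ on the first and $p''=0$ on the second. In particular, these two sections do not meet.

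Let $\theta$ vary over the generic points of a large box. Let $Y$ be the space of triples consisting of $\theta$, a stable curve, and flat $\mathrm{SO}(3)$-bundles on the punctured components of its normalisation, such that
\begin{itemize}
\item the angle at $x_i$ is $2\pi\theta_i$, and the two branches of each node have a common angle $2\pi\beta$ with $0<\beta<\frac12$; and
\item on no component does the holonomy fix a point of $\CP$.
\end{itemize}
Charts on $Y$ are given by the moduli and holonomies of the pieces, together with a pair $(t,m)$ satisfying $|m|=|t|^\beta$ for each neck, modulo the compact group of changes of flat frames. Equivalently, take the bundle of holonomies over the real oriented blow-up of $\Mbar_{g,n}$, discard the points violating the conditions above, and collapse the tori $(\arg t,\arg m)$ at the boundary. Finitely many charts suffice, so $Y$ is an orbifold with definable coarse space.

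A change of plumbing coordinates multiplies $t,m,u,p,p'$ by powers of holomorphic units. Hence, the families~\eqref{eq:neck} glue to a family of prestable curves with $\CP$-bundles over $Y$, still denoted $P_\theta$. The sign ambiguity in $u$ only enlarges the finite stabilisers.

\subsection{The averaging map}

Since $Y$ is not compact, we need some control on cocycles in order to average them. Consider cochains on the continuous definable simplices $\Delta$ of a definable set $Z$. Call a cochain \emph{bounded} if it is a bounded Borel function on every definable family of simplices. Call a cocycle \emph{tame} if it has the form $\Delta\mapsto\int_{\Phi\circ\Delta}\alpha$, where $\Phi$ is a continuous definable map from $Z$ to a compact Nash manifold with boundary and $\alpha$ is a smooth closed form. Stokes' theorem holds for such integrals~\cite{hub}.

\begin{lemma}\label{lem:tame}
Tame cocycles are bounded. Every class in $H^*(Z)$ has a tame representative, and any two differ by the coboundary of a bounded cochain.
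\end{lemma}

\begin{proof}
By uniform finiteness and the Cauchy--Crofton formula, the members of a definable family of simplices in a compact subset of Euclidean space have bounded volume, counted with multiplicity. So the integral of any smooth form is a bounded cochain.

By triangulation, there is a definable homotopy equivalence $\Phi_0$ from $Z$ to a compact Nash manifold with boundary. This gives existence. Any other $\Phi$ is definably homotopic to $\Phi_0$ followed by a Nash map, and integration over the prisms of the homotopy is a bounded cochain. We are reduced to two cohomologous forms on the same manifold, where we integrate a primitive of their difference.
\end{proof}

Take a definable triangulation of $\Mbar_{g,n}$ that respects topological types and automorphism groups. For each simplex $\Delta$, choose a marking of the curves over its interior, which induces markings over the faces. Keeping $\rho\in X(\theta)$ constant then gives a lift $\Delta_\rho\colon\Delta\to Y$, and these lifts form a definable family. The lift exists for almost all $\rho$. Indeed, the angles $\beta_e$ have an absolutely continuous law, and a violation of the conditions defining $Y$ forces a nontrivial affine relation among them.

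For a class $c\in H^*(Y)$, choose a tame representative and set
\[
\langle c\rangle(\Delta)=\int_{X(\theta)}c(\Delta_\rho)\,\dd\nu(\rho).
\]
By invariance of $\nu$, this is independent of the marking, so averaging commutes with the coboundary. By Lemma~\ref{lem:tame}, we obtain a class $\langle c\rangle\in H^*(\Mbar_{g,n})$, which is a bounded Borel function of $\theta$ on the box.

The construction is unchanged by subdivision, and applies in the same way after pullback along a definable map from a compact definable set. It is therefore natural. Evaluation on products of simplices shows that it commutes with external products. In particular, it is linear over $H^*(\Mbar_{g,n})$.

\begin{lemma}\label{lem:flat}
Let $L_i$ be the line bundle on $Y$ tangent to the fibre over $x_i$ at $p=0$. Then $\langle c_1(L_i)\,c\rangle=\theta_i\psi_i\,\langle c\rangle$.
\end{lemma}

\begin{proof}
Fix $\theta$. Choose definable classifying maps for $L_i$ and for the cotangent line at $x_i$, and let $A$ and $A'$ be the resulting connection forms on their circle bundles. Over $\Delta_\rho$, a definable choice of cotangent direction $\dd z$ determines the direction of $\partial_p=z^{\theta_i}\partial_w$, up to a constant rotation. Turning the first by an angle $\varphi$ turns the second by $\theta_i\varphi$. So the pullback of $A-\theta_iA'$ to $\Delta_\rho$ is independent of the choice and compatible with faces. If $\alpha$ represents $c$, then integration of $(A-\theta_iA')\wedge\alpha$ is a bounded cochain on the lifted simplices, whose coboundary is a tame representative of $(c_1(L_i)-\theta_i\psi_i)\,c$. Now average.
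\end{proof}

\subsection{Counting sections}

Let $\mathfrak{B}$ be the smooth stack of $n$-pointed genus $g$ prestable curves $C$ with a $\CP$-bundle $P$. A \emph{stable section} is a genus $g$ stable map to $P$, of degree one over each component of $C$, whose $i$th marked point lies over $x_i$. Stable sections of degree $d$ form a proper family over $\mathfrak{B}$ of virtual relative dimension $d+1-g$. Given classes $\gamma_i$ on the fibres over $x_i$, push forward the virtual class with these insertions and sum over $d$ to obtain
\[
\Omega(P;\gamma_1,\ldots,\gamma_n)\in H^*(\mathfrak{B}).
\]
We use the usual properties of these Gromov--Witten classes: they commute with base change, are deformation invariant, and split at a node of $C$ by insertion of the diagonal~\cite{beh}. Insertions equal to $1$ are omitted. Define
\[
\cS_{g,n}(\theta)=\langle\Omega(P_\theta)\rangle\in H^*(\Mbar_{g,n}).
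\]

\begin{proposition}\label{prop:count}
For generic positive $\theta$, we have $V_{g,n}(\theta)=\int_{\Mbar_{g,n}}\cS_{g,n}(\theta)$. In particular, the volume is finite.
\end{proposition}

\begin{proof}
The part $c$ of $\Omega(P_\theta)$ of codimension $N$ comes from the degree $d_0=-(2g-2+n)$. It lifts to a class with support in the closed set $Y_0\subset Y$ where a stable section of degree $d_0$ exists.

We first identify $Y_0$. On a component of the stable curve, a section $s$ is not flat, so $\nabla s$ is a nonzero section of $s^*T\otimes\omega_{\log}$. It vanishes at any special point where $s$ passes through $p=0$ or $p=\infty$. Hence, these components contribute at least $d_0$ to the degree, and each vertical component contributes at least $2$.

Consider the chain over a node. Each of its two links contributes at least $1$, unless it carries the section of degree $-1$. In that case, the loss is made up at the adjacent outer node, by a zero of $\nabla s$ or a vertical component. If both links carry their negative sections, then a vertical component is needed between them. So each node raises the degree by at least $1$.

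It follows that degree $d_0$ occurs precisely when $C$ is smooth, there are no vertical components, and $\nabla s$ is nowhere zero. This says that $s$ is a locally injective developing map with $w\sim\mathrm{const}\cdot z^{\theta_i}$ at $x_i$. A section of negative degree is unique, so $Y_0=\Sph_{g,n}(\theta)$. For fixed $\rho$, each such section is a reduced point of the space of sections over Teichm\"uller space. Indeed, $H^0(s^*T)=0$, and the obstruction map $H^1(T_C(-\sum x_i))\to H^1(s^*T)$ is the isomorphism induced by $\nabla s$. So $c$ has local degree one there.

The set $Y_0$ is definable. In a chart, the family~\eqref{eq:neck} depends analytically on $u$, $m$ and the data of the pieces, on a neighbourhood of the compact closure of their range. By properness, the existence of a stable section of degree $d_0$ is an analytic condition on these parameters. The equation $|m|=|t|^\beta$ is definable.

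Take a tame representative of $c$. By Lemma~\ref{lem:tame}, there is a bounded cochain $c'$ on $Y\setminus Y_0$ such that $(c,c')$ represents the class with support. Cover $\M_{g,n}$ by finitely many definable charts $U_a/G_a$, with $U_a$ open in Teichm\"uller space and $G_a$ finite. Choose continuous definable functions $h_a\geq0$ on $\M_{g,n}$, positive exactly on these charts. For weights $w_a>0$, let $D_a\subset U_a$ be the set where $w_ah_a$ is largest. A given point is involved in a tie only for a null set of weights. So by Fubini's theorem, we can choose the weights so that the lifts $\partial D_{a,\rho}$ avoid $Y_0$ for almost all $\rho$. Refining the triangulation accordingly, we obtain
\[
V_{g,n}(\theta)=\sum_a\frac1{|G_a|}\int_{X(\theta)}\big[c(D_{a,\rho})-c'(\partial D_{a,\rho})\big]\,\dd\nu(\rho).
\]
Both terms are bounded. The chain $\sum_aD_a/|G_a|$ projects to the fundamental cycle of $\Mbar_{g,n}$, so the second terms cancel by invariance of $\nu$, and the first terms give $\int\langle c\rangle$.
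\end{proof}

\section{The structure of the averaged classes}\label{sec:structure}

\subsection{Shifting and gluing}

\begin{lemma}\label{lem:tail}
Consider a family of surfaces $\mathbb{F}_1$ over a two-pointed rational curve. Let $e$ and $e'$ be the points where the negative section meets the two marked fibres. Then the virtual classes of stable sections push forward to $[e]\otimes[e']+1\otimes1$ on the product of these fibres.
\end{lemma}

\begin{proof}
In degree $-1$, there is only the negative section, which is unobstructed. In degree $1$, exactly one section joins two general points of the fibres. In higher degree, the virtual relative dimension exceeds two.
\end{proof}

Let $P'$ be the elementary modification of $P$ at a point $e$ over $x_i$. Blow up $C\times\mathbb{A}^1$ at $(x_i,0)$, pull back $P$, and modify it at $e$ along the strict transform of $x_i\times\mathbb{A}^1$. This degenerates $P'$ to $P$ with a tail $\mathbb{F}_1$, whose negative section meets $P$ at $e$. By Lemma~\ref{lem:tail},
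\begin{equation}\label{eq:hecke}
\Omega(P')=\Omega(P;[e]).
\end{equation}

\begin{proposition}\label{prop:shift}
The class $\cS_{g,n}(\theta)$ is even in each $\theta_i$ and satisfies
\begin{equation}\label{eq:shift}
\cS_{g,n}(\ldots,\theta_i+1,\ldots)-\cS_{g,n}(\ldots,\theta_i-1,\ldots)=\theta_i\psi_i\,\cS_{g,n}(\theta).
\end{equation}
\end{proposition}

\begin{proof}
The bundle $P_\theta$ is even in $\theta_i$. The difference $[p=0]-[p=\infty]$ is the pullback of $c_1(L_i)$, so the recursion follows from equation~\eqref{eq:hecke} and Lemma~\ref{lem:flat}.
\end{proof}

For a stable graph $\Gamma$ with edge set $E$, let $\iota_\Gamma\colon\Mbar_\Gamma=\prod_v\Mbar_{g_v,n_v}\to\Mbar_{g,n}$ be the gluing map.

\begin{proposition}\label{prop:glue}
We have
\begin{equation}\label{eq:glue}
\iota_\Gamma^*\,\cS_{g,n}(\theta)=\int_{(0,1)^E}\bigotimes_v\cS_{g_v,n_v}\,\prod_{e\in E}\dd\beta_e ,
\end{equation}
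where the $i$th leg carries the argument $\theta_i$ and the two halves of $e$ carry $\beta_e$ and $1-\beta_e$.
\end{proposition}

\begin{proof}
Over $\Mbar_\Gamma$, the lifts $\Delta_\rho$ do not depend on the twists at the nodes. Integrating these out turns $\nu$ into $\prod_e\dd\beta_e\prod_v\dd\nu_v$, with $0<\beta_e<\frac12$. Fix $\beta$ such that the angles at each vertex are generic.

The chain over a node contributes the composition of two of the classes in Lemma~\ref{lem:tail}. Since the two negative sections are disjoint, this is
\[
[p=\infty]\otimes1+1\otimes[p'=0].
\]
The two branches have exponents $\beta$ and $-\beta$. By equation~\eqref{eq:hecke}, the two terms change these to $(\beta-1,-\beta)$ and $(\beta,1-\beta)$. Now average on each factor and use evenness. The two integrals over $(0,\frac12)$ combine to the integral over $(0,1)$.
\end{proof}

\subsection{Restriction to smooth curves}

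We need the asymptotic series of the Bessel function,
\[
b(\theta,\psi)=\frac1{\sqrt{\pi\psi}}\int e^{\theta s-(2\cosh s-2)/\psi}\,\dd s=\sum_{k\geq0}\frac{\psi^k}{k!}\prod_{l=1}^k\frac{4\theta^2-(2l-1)^2}{16}.
\]
It satisfies $b(\theta+1,\psi)-b(\theta-1,\psi)=\theta\psi\,b(\theta,\psi)$. Define constants $\ell_k$ by $\sum_{k\geq1}\ell_k\psi^k=-\log b(0,\psi)$, and set
\begin{gather*}
K(\sigma)=\exp\Big(\sum_{k\geq1}\sigma^k\ell_k\kappa_k\Big),\qquad
\varphi_j(\theta,\psi)=\sin(\pi j\theta)\,b(\theta,\sigma_j\psi),\\
\Theta_{g,n}(j)=(2\sigma_j)^{1-g}\Big(\frac2{\pi j}\Big)^{2g-2+n}K(\sigma_j).
\end{gather*}

\begin{proposition}\label{prop:smooth}
On $\M_{g,n}$, we have $\displaystyle\cS_{g,n}(\theta)=\varepsilon(\theta)\sum_{j\geq1}\Theta_{g,n}(j)\prod_{i=1}^n\varphi_j(\theta_i,\psi_i)$.
\end{proposition}

\begin{proof}
Let $\mathfrak{B}^\pm\to\M_{g,n}$ be the two components of the stack of $\CP$-bundles on smooth curves. By Atiyah and Bott, the cohomology of each fibre is generated by the K\"unneth components of the Pontryagin class $p_1$ of the universal bundle~\cite{ati-bot}. It follows that $H^*(\mathfrak{B}^\pm)$ is spanned by the classes
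\begin{equation}\label{eq:generators}
\pi_*\big(\alpha\cdot\mathrm{pr}_1^*p_1\cdots\mathrm{pr}_k^*p_1\big),\qquad\alpha\in H^*(\mathcal{C}^k),
\end{equation}
where $\pi\colon\mathcal{C}^k\to\M_{g,n}$ is a fibre power of the universal curve. Indeed, this formula defines a map from a sum of shifts of the complexes $R\pi_*\mathbb{R}$ to the direct image of $\mathbb{R}_{\mathfrak{B}^\pm}$, which is onto on cohomology sheaves. The source is a sum of shifted semisimple local systems, so a direct summand of it maps isomorphically.

For fixed $\rho$, the bundle $P_\theta$ on the universal curve over Teichm\"uller space is flat away from the sections $x_i$. Near $x_i$, it reduces to a circle bundle. There, add to the flat connection $\theta_i$ times the connection form of a fixed unitary connection on $\mathcal{O}(-x_i)$ that is trivial outside a tubular neighbourhood. The result is a smooth connection, whose Pontryagin form is independent of $\rho$ and represents $\sum_i\theta_i^2[x_i]^2$. Extend the connection arbitrarily in the directions of $X(\theta)$, which averaging does not see.

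Substituting in~\eqref{eq:generators}, we find that $\cS_{g,n}(\theta)=W^+A^+(\theta)+W^-A^-(\theta)$ on $\M_{g,n}$, where $A^\pm$ are polynomials in $\theta$ with coefficients in $H^*(\M_{g,n})$. For $\theta\in\mathbb{Z}^n$, the bundle $\mathbb{P}(\mathcal{O}\oplus\mathcal{O}(-\sum\theta_ix_i))$ also has Pontryagin class $\sum_i\theta_i^2[x_i]^2$. So its class $\Omega$ equals $A^+(\theta)$ if $\sum\theta_i\equiv n\pmod2$, and $A^-(\theta)$ otherwise. We claim that this class is
\[
\sum_{\sigma=\pm1}(2\sigma)^{g-1}K(\sigma)\prod_{i=1}^n\sigma^{\theta_i}\,b(\theta_i,\sigma\psi_i).
\]
For $\theta\in\{0,1\}^n$, equation~\eqref{eq:hecke} identifies it with the Gromov--Witten class of $\CP$, with a point inserted wherever $\theta_i=1$. The claim is then Givental's formula for $\CP$, restricted to smooth curves~\cite{giv,tel,doss}. By equation~\eqref{eq:hecke} again, both sides satisfy the recursion~\eqref{eq:shift}, so the claim holds on $\mathbb{Z}^n$.

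Each parity class is Zariski dense, so $A^+=\sum_\sigma(2\sigma)^{g-1}\sigma^nK(\sigma)\prod_ib(\theta_i,\sigma\psi_i)$, and $A^-$ is the same with $\sigma^{n+1}$. On inserting equation~\eqref{eq:witten}, only the terms with $\sigma=\sigma_j$ survive, and these give the stated formula.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\subsection{An ELSV formula}

Define
\[
E_{jk}(\psi,\psi')=\frac1{\psi+\psi'}\bigg[\frac{\sigma_j}2\,\delta_{jk}-\int_0^1\varphi_j(\beta,\psi)\,\varphi_k(1-\beta,\psi')\,\dd\beta\bigg].
\]
Lemma~\ref{lem:edge} below, whose proof is independent of this subsection, shows that this is a symmetric power series with coefficients of size $O((1+|j-k|)^{-2})$. Let
\begin{equation}\label{eq:graph}
\cG_{g,n}(\theta)=\varepsilon(\theta)\sum_\Gamma\sum_{j}\frac1{|\mathrm{Aut}\,\Gamma|}\,\iota_{\Gamma*}\bigg[\prod_v\Theta_{g_v,n_v}(j_v)\prod_{e=\{h,h'\}}E_{j_hj_{h'}}(\psi_h,\psi_{h'})\prod_{i=1}^n\varphi_{j_i}(\theta_i,\psi_i)\bigg].
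\end{equation}
Here, $\Gamma$ runs over stable graphs of type $(g,n)$, and $j$ assigns a positive integer to each vertex, which is inherited by its half-edges and legs.

The vertex weights are $O(j^{-(2g_v-2+n_v)})$ and the graphs are connected. So the sum converges absolutely when $2g-2+n>1$. When $2g-2+n=1$, it is a combination of sawtooth series and absolutely convergent ones. In all cases, the truncations to $j\leq J$ converge boundedly on bounded sets of $\theta$, with polynomial growth in $\theta$.

\begin{theorem}\label{thm:elsv}
For almost all $\theta$, we have $\cS_{g,n}(\theta)=\cG_{g,n}(\theta)$. Hence, for almost all positive $\theta$,
\[
V_{g,n}(\theta)=\int_{\Mbar_{g,n}}\cG_{g,n}(\theta).
\]
\end{theorem}

\begin{proof}
First, observe that $\cG$ shares the three properties of Section~\ref{sec:structure}. Proposition~\ref{prop:smooth} holds by construction, and Proposition~\ref{prop:shift} follows from the recursion for $b$. For Proposition~\ref{prop:glue}, pull back a truncated sum to a boundary divisor, as in the usual treatment of Givental's action~\cite{ppz1}. Either the node splits a vertex, which gives the factor $\frac12\sigma_j\delta_{jk}$, or it is an edge, which gives $-(\psi+\psi')E_{jk}$. These add up to $\int_0^1\varphi_j(\beta,\psi)\,\varphi_k(1-\beta,\psi')\,\dd\beta$, as required. Iterate, and let $J\to\infty$.

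Let $D=\cS-\cG$. We prove by induction on $2g-2+n$ that, for all $\theta_2,\ldots,\theta_n\notin\frac12\mathbb{Z}$, the class $D_{g,n}(\theta)$ vanishes for almost all $\theta_1$. By Proposition~\ref{prop:shift}, it suffices to treat $\theta_1\in(0,1)$.

Take $G$ large, and let $U\subset\Mbar_{G+g,n}$ be the open set where the component carrying $x_1$ has geometric genus at least $G$. Stratify $U$ by the dual graph obtained by smoothing all nodes away from this component. Each stratum is a finite quotient of $\M_{G',k}\times\prod_v\Mbar_{g_v,n_v}$, with $G'\geq G$. The Euler class of its normal bundle is $\prod(-\psi-\psi')$, taken over the nodes on the large component.

By the stability theorems of Harer and Looijenga, $H^*(\M_{G',k})$ agrees with $H^*(\M_{G'})[\psi_1,\ldots,\psi_k]$ in a range of degrees that grows with $G'$~\cite{har,loo}. We take $G$ so large that this range includes all degrees up to $2N$, and work in those degrees. Multiplication by each Euler class is then injective. By the Gysin sequence, a class on an open union of strata vanishes if it vanishes on each stratum.

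The stratum $Z=\M_{G,2}\times\Mbar_{g,n}$ is closed in $U$. On every other stratum, each factor satisfies $2g_v-2+n_v<2g-2+n$ and has a node on the large component. So for generic $(\theta_0,\theta_2,\ldots,\theta_n)$, the class $D_{G+g,n}(\theta_0,\theta_2,\ldots,\theta_n)$ vanishes on that stratum, by Propositions~\ref{prop:glue} and~\ref{prop:smooth} and the inductive hypothesis. It therefore vanishes on $U\setminus Z$. Consequently, its restriction to $Z$, namely
\[
\int_0^1\cS_{G,2}(\theta_0,1-\beta)\big|_{\M_{G,2}}\otimes D_{g,n}(\beta,\theta_2,\ldots,\theta_n)\,\dd\beta ,
\]
is divisible by $\psi+\psi'$.

Suppose that $D'(\beta)$ is the part of $D_{g,n}(\beta,\theta_2,\ldots,\theta_n)$ of lowest degree that does not vanish almost everywhere on $(0,1)$. In this degree, the restriction is
\[
\pm\,1\otimes\sum_{j\geq1}c_j\sin(\pi j\theta_0)\int_0^1\sin(\pi j\beta)\,D'(\beta)\,\dd\beta ,
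\]
where $c_j=\pm2^{1-G}(2/\pi j)^{2G}$ is nonzero. A class pulled back from $\Mbar_{g,n}$ is divisible by $\psi+\psi'$ only if it is zero, since the $\psi$-class on $\M_{G,2}$ is a free variable. As $\theta_0$ varies, we find that all sine coefficients of the bounded function $D'$ vanish. This contradiction completes the induction. The last assertion follows from Proposition~\ref{prop:count}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:poly}]
The sign $\varepsilon(\theta)$ and the sines in equation~\eqref{eq:graph} are constant on a coset. The coefficient of $\psi^k$ in $b(\theta,\psi)$ is a polynomial in $\theta^2$ with leading term $\theta^{2k}/(4^kk!)$. So the degree is at most $N$, and only the graph without edges contributes in degree $N$. Now compare with equation~\eqref{eq:witten}.
\end{proof}

\subsection{From the ELSV formula to topological recursion}

The recursion is unchanged if we replace $x$ and $y$ by $X=-2\cosh t$ and $-z/2$, where $z=t^2$. Near $a_j$, write $t=\ii\pi j+s$ and
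\[
X-X(a_j)=\sigma_j(2\cosh s-2)=\tfrac12\zeta^2,\qquad\zeta=r_js+O(s^3),\qquad r_j^2=2\sigma_j .
\]
For a holomorphic form $\alpha$ near $a_j$, let $\LL_j[\alpha]=(2\pi\psi)^{-1/2}\int e^{-\zeta^2/2\psi}\alpha$, expanded formally in $\psi$. By the definition of $b$,
\begin{equation}\label{eq:gauss}
\LL_j[e^{\theta s}\,\dd s]=r_j^{-1}\,b(\theta,\sigma_j\psi)\qquad\text{and}\qquad\LL_j[\sinh(\theta t)\,\dd t]=\ii\,r_j^{-1}\,\varphi_j(\theta,\psi).
\end{equation}

We use Eynard's formula for the recursion with finitely many simple branch points~\cite{eyn,doss}. In our conventions, it states that $\omega_{g,n}$ is $\dd_1\cdots\dd_n$ of the integral of a sum over labelled stable graphs, as in equation~\eqref{eq:graph}, with the following weights.
\begin{itemize}
\item A vertex has weight $\exp(\sum_{k\geq0}\ell_{j,k}\kappa_k)$, where $\exp(-\sum_k\ell_{j,k}\psi^k)=\LL_j[-\dd z/2]$ and $\kappa_0=2g_v-2+n_v$.
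\item An edge has weight $B_{jk}=(\LL_j\otimes\LL_k)\big[\omega_{0,2}-\delta_{jk}\,\dd\zeta\,\dd\zeta'/(\zeta-\zeta')^2\big]$.
\item A leg has weight $\Xi_j(z,\psi)$, the principal part at $z=a_j$ of $\sum_{k\geq0}(2k-1)!!\,\psi^k\zeta^{-2k-1}$.
\end{itemize}

\begin{lemma}\label{lem:edge}
We have $B_{jk}=4E_{jk}/(r_jr_k)$, and each coefficient of this series is $O((1+|j-k|)^{-2})$.
\end{lemma}

\begin{proof}
The form defining $B_{jk}$ is $\dd\,\dd'h$, where $h=\log(z-z')-\delta_{jk}\log(\zeta-\zeta')$. Integration by parts gives
\[
(\psi+\psi')B_{jk}=(\LL_j\otimes\LL_k)\big[(\partial_X+\partial_{X'})h\;\dd X\,\dd X'\big]=\delta_{jk}-(\LL_j\otimes\LL_k)\bigg[\frac{\dot X(z)-\dot X(z')}{z-z'}\,\dd z\,\dd z'\bigg],
\]
where $\dot X=\dd X/\dd z=-\sinh(t)/t$. The last form equals
\[
-4\,\frac{t'\sinh t-t\sinh t'}{t^2-t'^2}\,\dd t\,\dd t'=-4\int_0^1\sinh(\beta t)\sinh((1-\beta)t')\,\dd\beta\;\dd t\,\dd t' .
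\]
The identity now follows from equation~\eqref{eq:gauss}. For the estimate, expand $\omega_{0,2}=\big[(t-t')^{-2}-(t+t')^{-2}\big]\dd t\,\dd t'$ at $(\ii\pi j,\ii\pi k)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Finiteness was proved in Proposition~\ref{prop:count}. Since $\LL_j[-t\,\dd t]=-\ii\pi j\,r_j^{-1}b(0,\sigma_j\psi)$, the vertex weight is
\[
\Big(\frac{\ii r_j}{\pi j}\Big)^{2g_v-2+n_v}K(\sigma_j)=\ii^{\,2g_v-2+n_v}\Big(\frac{r_j}2\Big)^{n_v}\Theta_{g_v,n_v}(j).
\]
For the legs, we claim that
\[
\Xi_j(z,\psi)=\frac{2\ii}{r_j}\int_0^\infty e^{-\theta t}\varphi_j(\theta,\psi)\,\dd\theta .
\]
Each coefficient on either side is a rational function of $z$ that vanishes at infinity and has a pole only at $a_j$. So it suffices to compare residues against $e^{\lambda s}\,\dd s$ for all $\lambda$. On the left, this residue is $\LL_j[e^{\lambda s}\,\dd s]$. On the right, only the term $e^{\ii\pi j\theta}/2\ii$ of the sine contributes, and the residue is $r_j^{-1}b(\lambda,\sigma_j\psi)$. These agree by equation~\eqref{eq:gauss}.

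Combine these weights with Lemma~\ref{lem:edge}. The factors $r_j/2$ cancel, leaving the overall constant $\ii^{\,2g-2+n}\,\ii^{\,n}=(-1)^N$. So the recursion with $j\leq J$ produces $(-1)^N\dd_1\cdots\dd_n$ of the Laplace transform of the truncation of $\varepsilon(\theta)\int\cG_{g,n}(\theta)$.

Each coefficient of $\Xi_j$ is $O(1/j)$, locally uniformly away from the branch points, so these differentials converge as $J\to\infty$. The Laplace transforms converge by dominated convergence, and Theorem~\ref{thm:elsv} identifies the limit.
\end{proof}

\appendix

\section{Table of spherical volumes}\label{sec:data}

Let $\bar\theta$ denote the distance from $\theta$ to the nearest even integer. Theorem~\ref{thm:elsv} gives the following formulas almost everywhere. The last sum runs over the three pairings $\{ab|cd\}$ of $\{1,2,3,4\}$.
\begin{align*}
V_{0,3}&=W^+(\theta)\in\{0,1\}\\
V_{1,1}&=\frac{\bar\theta\,(\theta^2-\bar\theta^2)}{96}\\
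V_{0,4}&=\frac{W^+(\theta)}4\sum_{i=1}^4\theta_i^2-\frac14\sum_{\{ab|cd\}}\int_0^1\beta^2\,V_{0,3}(\theta_a,\theta_b,1-\beta)\,V_{0,3}(\theta_c,\theta_d,1-\beta)\,\dd\beta
\end{align*}

The first formula recovers Eremenko's existence and uniqueness criterion for generic angles~\cite{ere}. The Gauss--Bonnet theorem requires $V_{g,n}$ to vanish when $\sum\theta_i<2g-2+n$, a fact not used in our proof. The second formula indeed vanishes exactly for $\theta<1$, among generic $\theta$.

When all four angles are small, the third formula is a multiple of an integral over the space of Euclidean quadrilaterals in $\mathbb{R}^3$ with edge vectors $v_i$ of length $\theta_i$. The integrand is
\[
\sum_{i=1}^4|v_i|^2-|v_1+v_2|^2-|v_1+v_3|^2-|v_1+v_4|^2 ,
\]
which vanishes because $v_1+v_2+v_3+v_4=0$.

\begin{small}
\begin{thebibliography}{99}

\bibitem{ati-bot} M.~F. Atiyah and R.~Bott. The Yang--Mills equations over Riemann surfaces. \emph{Philos. Trans. Roy. Soc. London A} 308, 1983.

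\bibitem{beh} K.~Behrend. Gromov--Witten invariants in algebraic geometry. \emph{Invent. Math.} 127, 1997.

\bibitem{bdklm} G.~Borot, N.~Do, M.~Karev, D.~Lewa\'nski and E.~Moskovsky. Double Hurwitz numbers: polynomiality, topological recursion and intersection theory. \emph{Math. Ann.} 387, 2023.

\bibitem{bdks} B.~Bychkov, P.~Dunin-Barkowski, M.~Kazarian and S.~Shadrin. Topological recursion for Kadomtsev--Petviashvili tau functions of hypergeometric type. \emph{J. London Math. Soc.} 109, 2024.

\bibitem{che-lin} C.-C. Chen and C.-S. Lin. Mean field equation of Liouville type with singular data: topological degree. \emph{Comm. Pure Appl. Math.} 68, 2015.

\bibitem{cemr} S.~Collier, L.~Eberhardt, B.~M\"uhlmann and V.~A. Rodriguez. The complex Liouville string: the matrix integral. Preprint, 2024.

\bibitem{do-kar} N.~Do and M.~Karev. Towards the topological recursion for double Hurwitz numbers. Preprint, 2018.

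\bibitem{do-nor} N.~Do and P.~Norbury. Weil--Petersson volumes and cone surfaces. \emph{Geom. Dedicata} 141, 2009.

\bibitem{vdd} L.~van den Dries. \emph{Tame topology and o-minimal structures}. Cambridge University Press, 1998.

\bibitem{vdd-mil} L.~van den Dries and C.~Miller. Geometric categories and o-minimal structures. \emph{Duke Math. J.} 84, 1996.

\bibitem{doss} P.~Dunin-Barkowski, N.~Orantin, S.~Shadrin and L.~Spitz. Identification of the Givental formula with the spectral curve topological recursion procedure. \emph{Comm. Math. Phys.} 328, 2014.

\bibitem{elsv} T.~Ekedahl, S.~Lando, M.~Shapiro and A.~Vainshtein. Hurwitz numbers and intersections on moduli spaces of curves. \emph{Invent. Math.} 146, 2001.

\bibitem{ere} A.~Eremenko. Metrics of positive curvature with conic singularities on the sphere. \emph{Proc. Amer. Math. Soc.} 132, 2004.

\bibitem{emp} A.~Eremenko, G.~Mondello and D.~Panov. Moduli of spherical tori with one conical point. \emph{Geom. Topol.} 27, 2023.

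\bibitem{eyn} B.~Eynard. Invariants of spectral curves and intersection theory of moduli spaces of complex curves. \emph{Commun. Number Theory Phys.} 8, 2014.

\bibitem{eyn-ora} B.~Eynard and N.~Orantin. Invariants of algebraic curves and topological expansion. \emph{Commun. Number Theory Phys.} 1, 2007.

\bibitem{eyn-ora-wp} B.~Eynard and N.~Orantin. Weil--Petersson volume of moduli spaces, Mirzakhani's recursion and matrix models. Preprint, 2007.

\bibitem{gie} D.~Gieseker. A degeneration of the moduli space of stable bundles. \emph{J. Differential Geom.} 19, 1984.

\bibitem{giv} A.~Givental. Semisimple Frobenius structures at higher genus. \emph{Int. Math. Res. Not.}, 2001.

\bibitem{gol} W.~M. Goldman. Invariant functions on Lie groups and Hamiltonian flows of surface group representations. \emph{Invent. Math.} 85, 1986.

\bibitem{har} J.~L. Harer. Stability of the homology of the mapping class groups of orientable surfaces. \emph{Ann. of Math.} 121, 1985.

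\bibitem{hub} A.~Huber. The period isomorphism in tame geometry. \emph{Math. Nachr.}, 2024.

\bibitem{jef-wei} L.~C. Jeffrey and J.~Weitsman. Toric structures on the moduli space of flat connections on a Riemann surface: volumes and the moment map. \emph{Adv. Math.} 106, 1994.

\bibitem{loo} E.~Looijenga. Stable cohomology of the mapping class group with symplectic coefficients and of the universal Abel--Jacobi map. \emph{J. Algebraic Geom.} 5, 1996.

\bibitem{luo} F.~Luo. Monodromy groups of projective structures on punctured surfaces. \emph{Invent. Math.} 111, 1993.

\bibitem{mcm} C.~T. McMullen. The Gauss--Bonnet theorem for cone manifolds and volumes of moduli spaces. \emph{Amer. J. Math.} 139, 2017.

\bibitem{mir} M.~Mirzakhani. Simple geodesics and Weil--Petersson volumes of moduli spaces of bordered Riemann surfaces. \emph{Invent. Math.} 167, 2007.

\bibitem{mon-pan} G.~Mondello and D.~Panov. Spherical surfaces with conical points: systole inequality and moduli spaces with many connected components. \emph{Geom. Funct. Anal.} 29, 2019.

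\bibitem{ppz1} R.~Pandharipande, A.~Pixton and D.~Zvonkine. Relations on $\Mbar_{g,n}$ via 3-spin structures. \emph{J. Amer. Math. Soc.} 28, 2015.

\bibitem{ppz2} R.~Pandharipande, A.~Pixton and D.~Zvonkine. Tautological relations via $r$-spin structures. \emph{J. Algebraic Geom.} 28, 2019.

\bibitem{rue-sul} D.~Ruelle and D.~Sullivan. Currents, flows and diffeomorphisms. \emph{Topology} 14, 1975.

\bibitem{sau} A.~Sauvaget. Volumes of moduli spaces of flat surfaces. Preprint, 2020.

\bibitem{sei} P.~Seidel. $\pi_1$ of symplectic automorphism groups and invertibles in quantum homology rings. \emph{Geom. Funct. Anal.} 7, 1997.

\bibitem{twz} S.~P. Tan, Y.~L. Wong and Y.~Zhang. Generalizations of McShane's identity to hyperbolic cone-surfaces. \emph{J. Differential Geom.} 72, 2006.

\bibitem{tel} C.~Teleman. The structure of 2D semi-simple field theories. \emph{Invent. Math.} 188, 2012.

\bibitem{wit} E.~Witten. On quantum gauge theories in two dimensions. \emph{Comm. Math. Phys.} 141, 1991.

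\end{thebibliography}
\end{small}

\end{document}
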